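\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The limit of the continuity method]{The limit of the continuity method on K-unstable Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a K-unstable Fano manifold the solutions of Aubin's continuity method converge, without passing to a subsequence, to a twisted K\"ahler-Einstein metric on a variety which is independent of the initial metric. We identify this variety with the twisted K-polystable degeneration of Blum, Liu and Zhou. The volume forms converge to a measure whose support is exactly the minimal optimal destabilizing center. This yields a canonical multiplier ideal sheaf which always destabilizes, and a formula localizing the Futaki invariant on its zero set. We also show that the potentials blow up at a logarithmic rate.
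\end{abstract}

\maketitle

\section{Introduction}

A Fano manifold carries a K\"ahler-Einstein metric exactly when it is K-polystable \cite{CDS,Tian,Berman}. On the other Fano manifolds the analytic methods for finding such a metric must fail, and one would like to read off a canonical algebraic object from the failure. For the K\"ahler-Ricci flow this was achieved by Chen, Sun and Wang \cite{CSW} and by Han and Li \cite{HL}. Here we do it for the continuity method.

We begin with the method itself \cite{Aubin}. Let $X$ be a Fano manifold of dimension $n$ and put $V=c_1(X)^n$ and $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. Given a K\"ahler form $\alpha\in c_1(X)$, one looks for K\"ahler forms $\omega_t=\alpha+dd^c\varphi_t$ with
\begin{equation}\label{eq:CM}
\Ric(\omega_t)=t\omega_t+(1-t)\alpha .
\end{equation}
If $\Ric(\alpha)-\alpha=dd^ch$ and $\int_Xe^h\alpha^n=V$, then we can normalize $\varphi_t$ so that $\omega_t^n=e^{h-t\varphi_t}\alpha^n$. We assume throughout that $X$ is \emph{K-unstable}, which means that
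\[
\delta:=\delta(X)=\inf_v\frac{A_X(v)}{S_X(v)}<1 .
\]
Here $v$ runs over divisorial valuations, $A_X$ is the log discrepancy, and $S_X$ is the expected vanishing order of $-K_X$. Then (\ref{eq:CM}) has a unique solution for $0\le t<\delta$ and has none for $t=\delta$ \cite{BM,Sz1,BBJ,CRZ}. The question is what happens as $t\to\delta$.

The first answers concerned the place where the solutions blow up. Nadel \cite{N1} attached a multiplier ideal subvariety of $X$ to a suitable sequence $t_i\to\delta$. In \cite{N2} he showed that the volume forms $\omega_{t_i}^n$ concentrate on it, and he constrained its position by means of the Futaki invariant \cite{Futaki}
\[
F(\xi)=\int_X\xi(h)\,\alpha^n
\]
of a holomorphic vector field $\xi$. Futaki and Sano \cite{FS} refined this constraint on toric manifolds, and they expected that multiplier ideal subschemes should always destabilize $X$ in an appropriate sense. Subsequential limits of the potentials were studied further in \cite{To,MT}, and destabilizing multiplier ideals coming from flows in \cite{Hi}.

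Limits of the metrics were found by Shi and Zhu \cite{SZ} in a rotationally symmetric example, and along subsequences by Li \cite{Li2} for a particular $\alpha$ on toric manifolds. In general, Datar and Sz\'ekelyhidi \cite{DaS} proved that subsequences converge to twisted K\"ahler-Einstein metrics on $\Q$-Fano varieties, and obtained destabilizing test configurations from these limits; see also \cite{RS}. This left open whether the limit depends on the subsequence or on $\alpha$.

On the algebraic side there are canonical candidates for both the limit and the blow-up locus. Call a divisorial valuation \emph{optimal} if it attains the infimum defining $\delta$.

\begin{theorem}[Blum-Liu-Zhou \cite{BLZ}, Zhuang \cite{Zh}; see also \cite{LXZ}]\label{thm:BLZ}
The number $\delta$ is rational and optimal valuations exist. Each of them induces a special test configuration of $X$, whose central fibre has the same $\delta$. Up to isomorphism exactly one of these central fibres is \emph{twisted K-polystable}, in the sense that all of its own optimal valuations induce product test configurations. Moreover, among the centers on $X$ of the optimal valuations there is a smallest one.
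\end{theorem}

We denote the smallest center by $Z$. Blum, Liu and Zhou expected their degeneration to be related to the analytic limits; see the introduction of \cite{BLZ}. We shall describe the limit of (\ref{eq:CM}) from three sides: the metrics, the volume forms and the potentials. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a K-unstable Fano manifold. There are a $\Q$-Fano variety $X_\infty$, a rational map $p:X_\infty\dashrightarrow X$ and an effective $\Q$-divisor $B$ on $X_\infty$, all depending only on $X$, such that the following hold for every K\"ahler form $\alpha\in c_1(X)$.
\begin{enumerate}
\item The equation
\begin{equation}\label{eq:limit}
\Ric(\omega_\infty)=\delta\omega_\infty+(1-\delta)(p^*\alpha+[B])
\end{equation}
has a solution $\omega_\infty\in c_1(X_\infty)$ with continuous potentials, unique up to automorphisms of $X_\infty$ preserving $p$ and $B$. It is a smooth K\"ahler metric on the set $X_\infty^\circ$ of smooth points outside $B$ at which $p$ is defined.
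\item As $t\to\delta$, the whole family $(X,\omega_t)$ converges in the Gromov-Hausdorff sense to the metric completion of $(X_\infty^\circ,\omega_\infty)$, which is homeomorphic to $X_\infty$. On $X_\infty^\circ$ the convergence is smooth in the sense of Cheeger-Gromov.
\item $X_\infty$ is the twisted K-polystable degeneration of Theorem \ref{thm:BLZ}.
\end{enumerate}
\end{theorem}

The second result says what is seen on $X$ itself.

\begin{theorem}\label{thm:volume}
The closure of the image of $p$ is $Z$. As $t\to\delta$, the measures $V^{-1}\omega_t^n$ converge weakly on $X$ to $\mu_\infty=p_*(V^{-1}\omega_\infty^n)$, whose support is $Z$. For a germ $f$ of a holomorphic function on $X$ and a sufficiently small neighborhood $U$ of its base point, the following are equivalent:
\begin{enumerate}
\item $f$ vanishes on $Z$;
\item $\int_U|f|^2e^{-t\varphi_t}\alpha^n=O(\delta-t)$ as $t\to\delta$;
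\item $\int_U|f|^2e^{-t\varphi_t}\alpha^n\to0$ along some sequence $t\to\delta$.
\end{enumerate}
\end{theorem}

Thus the multiplier ideal sheaf of the family of weights $t\varphi_t+\log(\delta-t)$ is a prime ideal. It is independent of $\alpha$ and of any choice of sequence, and it cuts out the center of an optimal destabilization. For this normalization of the potentials the expectation of Futaki and Sano therefore holds on every K-unstable Fano manifold. For Nadel's own subvarieties we obtain the following.

\begin{corollary}\label{cor:futaki}
Every multiplier ideal subvariety arising from (\ref{eq:CM}) contains $Z$. For every holomorphic vector field $\xi$ on $X$,
\begin{equation}\label{eq:localization}
F(\xi)=-\frac{1-\delta}{\delta}\,V\int_Z\dv(\xi)\,d\mu_\infty ,
\end{equation}
where the divergence is taken with respect to $e^h\alpha^n$.
\end{corollary}

If $F(\xi)=0$, it follows that $\operatorname{Re}\dv(\xi)$ is not positive everywhere on $Z$. If $\operatorname{Re}F(\xi)>0$, it is negative somewhere on $Z$. For K-unstable $X$ these two statements contain the theorem of \cite{N2} and Theorem 1.2 of \cite{FS} respectively.

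The third result is the order of the blow-up.

\begin{theorem}\label{thm:rate}
There is a constant $C=C(X,\alpha)>0$ such that for $t$ close to $\delta$
\[
C^{-1}\log\frac1{\delta-t}\le\osc_X\varphi_t\le C\log\frac1{\delta-t}.
\]
In particular $(\delta-t)^{C'}\alpha\le\omega_t\le(\delta-t)^{-C'}\alpha$ for some $C'$.
\end{theorem}

\begin{remark}
For K-semistable $X$ the twisting term disappears in the limit, and the analogue of Theorem \ref{thm:main} follows from \cite{DaS} and \cite{LWX}. We do not prove that $\varphi_t-\sup\varphi_t$ converges, nor that Nadel's sheaf, which is defined by these functions, is independent of the sequence.
\end{remark}

An obstacle to Theorem \ref{thm:main}, pointed out in \cite[Section 3]{DaS}, is that pairs consisting of a variety and a current form an infinite dimensional space, where Luna's slice theorem is not available. We avoid this by degenerating the \emph{identity map} of $X$ in place of the form $\alpha$. The limit is a quasi-map to $X$. It is a point of a finite dimensional space which does not involve $\alpha$, and it determines the limit current for all $\alpha$ at once. (K-stability of quasi-maps from curves is studied in \cite{HH}.) We can then combine a slice argument with the connectedness of the limit set, as in \cite{Do,DS2,CSW}, while letting $\alpha$ vary. Theorem \ref{thm:volume} rests on a version of Nadel's integral identity for test configurations, and Theorem \ref{thm:rate} on a way of transplanting H\"older continuous potentials from a singular variety to nearby ones, given in the Appendix.

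\section{Twisted K\"ahler-Einstein quasi-maps}

We first fix notation and state the results that we quote. Metrics on the anticanonical bundle of a $\Q$-Fano variety $W$ of volume $V$ are written additively. Thus a metric $\phi$ has curvature $dd^c\phi$ and defines a measure $e^{-\phi}$. For bounded plurisubharmonic (psh) metrics we put
\[
\MA(\phi)=\frac{(dd^c\phi)^n}{V},\qquad
E(\phi,\rho)=\frac1{(n+1)V}\sum_{j=0}^n\int_W(\phi-\rho)(dd^c\phi)^j\wedge(dd^c\rho)^{n-j},
\]
and we omit the reference metric $\rho$ when it plays no role. On $X$ we write $\alpha=dd^c\psi$ with $e^{-\psi}=V^{-1}e^h\alpha^n$, and $\phi_t=\psi+\varphi_t$. Then (\ref{eq:CM}) reads
\[
\mu_t:=\MA(\phi_t)=e^{-t\phi_t-(1-t)\psi}.
\]
For any psh metric $\chi$, the equation $\Ric(\omega)=t\omega+(1-t)dd^c\chi$ is understood to mean that $\omega=dd^c\phi$ for a bounded psh $\phi$ with
\begin{equation}\label{eq:twisted}
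\MA(\phi)=e^{-t\phi-(1-t)\chi}.
\end{equation}

\begin{theorem}[Berndtsson \cite{Bn}; for singular $W$ see {\cite[Appendix C]{BBEGZ}, \cite[Proposition 5 and Section 6]{DaS}}]\label{thm:Bn}
Let $0<t<1$ and let $\chi$ be a psh metric such that
\[
D(\phi)=-tE(\phi)-\log\int_We^{-t\phi-(1-t)\chi}
\]
is finite on bounded psh metrics.
\begin{enumerate}
\item Along a geodesic $\phi^s$ of bounded metrics, $E$ is affine and $D$ is convex. The convexity persists if $\chi$ is replaced by a subgeodesic $\chi^s$ of bounded metrics.
\item Solutions of (\ref{eq:twisted}) minimize $D$.
\item Suppose that $\phi^0$ is a solution and that $D$ is constant along a geodesic segment or ray $\phi^s$. Then there is a holomorphic vector field $w$ with $\iota_wdd^c\chi=0$ such that the flow of $\operatorname{Im}w$ preserves $dd^c\phi^0$, and the flow of $\operatorname{Re}w$ at time $s$ pulls $dd^c\phi^0$ back to $dd^c\phi^s$.
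\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{DS1,Sz2,LS}; part (3) is {\cite[Theorem 1]{GKSS}}]\label{thm:compact}
For a sufficiently divisible $k$ there are $C,\gamma>0$, depending only on $X$ and $k$, with the following properties. Let $\omega=dd^c\phi\in c_1(X)$ be a K\"ahler form with $\Ric(\omega)\ge\frac\delta2\omega$. Let $\sigma_0,\dots,\sigma_N$ be a basis of $H^0(X,-kK_X)$, orthonormal for $\int|\sigma|^2e^{-k\phi}\MA(\phi)$, and put $u=\phi-\frac1k\log\sum|\sigma_j|^2$.
\begin{enumerate}
\item The basis embeds $X$ in $\bP^N$, and $|u|+|\nabla u|_\omega\le C$ and $\omega_{FS}|_X\le C\omega$.
\item Any sequence of such forms and bases has a subsequence along which the images converge in the Hilbert scheme to a normal variety $W$, the metrics converge in the Gromov-Hausdorff sense, and the embeddings converge to a homeomorphism of the limit space onto $W$.
\item $|u(x)-u(x')|\le Cd_{\bP^N}(x,x')^\gamma$ for $x,x'\in X\subset\bP^N$.
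\end{enumerate}
\end{theorem}

Part (3) will be used only for the upper bound in Theorem \ref{thm:rate}.

Fix such a $k$ and an embedding $X\subset\bP^N$ by $|-kK_X|$. For $Y\subset\bP^N$ let $\hat Y\subset\C^{N+1}$ be the affine cone. We regard a metric on $\frac1k\mathcal O_Y(1)$ as a function on $\hat Y\setminus0$ with $\phi(cz)=\phi(z)+\frac1k\log|c|^2$. An example is $\phi_{FS}=\frac1k\log|z|^2$. A nowhere vanishing section $\theta$ of $K_Y^k(1)$ on $Y_{\rm reg}$ identifies $\mathcal O_Y(1)$ with $-kK_Y$. When $\theta$ needs to be displayed, we write the measure $e^{-\phi}$ as $e^{-\phi}|\theta|^{2/k}$.

Let ${\rm Hilb}$ be the Hilbert scheme containing $X$. The group $G=SL_{N+1}(\C)$ acts on
\[
\mathcal P={\rm Hilb}\times\bP(\operatorname{End}\C^{N+1})\qquad\text{by}\qquad L\cdot(Y,g)=(LY,gL^{-1}).
\]
Put $x_0=(X,{\rm id})$. We call $y=(W,g)\in\mathcal P$ a \emph{quasi-map} if $W$ is a $\Q$-Fano variety embedded by the complete system $|-kK_W|$ and $g(\hat W)\subset\hat X$. The components of $g$ are then sections of $-kK_W$. They define a rational map $p:W\dashrightarrow X$, and we write $kB$ for their common divisor. The function $\psi\circ g$ is a psh metric on $-K_W$, with
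\[
\psi\circ g=\tfrac1k\log|gz|^2+O(1),\qquad dd^c(\psi\circ g)=p^*\alpha+[B].
\]
Put $W^\circ=W_{\rm reg}\setminus\{gz=0\}$. We say that $y$ is \emph{solvable} if, for some K\"ahler form $\alpha=dd^c\psi\in c_1(X)$, there is a bounded solution of
\begin{equation}\label{eq:quasi}
\MA(\phi)=e^{-\delta\phi-(1-\delta)\psi\circ g}.
\end{equation}

A solution $\omega_t$ of (\ref{eq:CM}) with $t\ge\delta/2$ determines a point of $Gx_0$ up to the action of $SU(N+1)$. Indeed, an orthonormal basis embeds $X$ by some $L\in GL_{N+1}(\C)$, and we take the point $(LX,L^{-1})$.

\begin{proposition}\label{prop:limit}
Let $\psi_i\to\psi$ smoothly, all with positive curvature, and let $t_i\to\delta$. Let $\omega_i$ solve (\ref{eq:CM}) at time $t_i$ for $dd^c\psi_i$. Suppose that the associated points $(X_i,g_i)$ converge to $(W,g)\in\mathcal P$. Then $(W,g)$ is a quasi-map. Along a subsequence, $\omega_i$ converges smoothly on $W^\circ$ to a K\"ahler form $dd^c\phi$, where $\phi$ is a continuous solution of (\ref{eq:quasi}) on $W$. The Gromov-Hausdorff limit is the metric completion of $(W^\circ,dd^c\phi)$.
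\end{proposition}

\begin{proof}
For a fixed initial metric the limit equation is derived in \cite{DaS}. We give a direct argument which keeps track of $g$. Scale the $g_i$ so that $\|g_i\|=1$ and $g_i\to g$. Clearly $g(\hat W)\subset\hat X$. Let $\phi_i$ be the potential of $\omega_i$, regarded as a metric on $X_i$. By Theorem \ref{thm:compact}, $W$ is normal, and a subsequence of $\phi_i-\phi_{FS}$ converges uniformly to a continuous function $\phi-\phi_{FS}$ on $W$.

Near any point of $W_{\rm reg}$ the $X_i$ are graphs converging smoothly to $W$. Hence $\phi$ is psh, and $\MA(\phi_i)\to\MA(\phi)$ near such points. These are probability measures and $\MA(\phi)$ charges no proper subvariety. So no mass is lost, and the convergence holds on $\bP^N$. It follows that the coordinates are orthonormal for $\phi$. In particular $\hat W$ spans $\C^{N+1}$, and $g\not\equiv0$ on $\hat W$.

There are nowhere vanishing sections $\theta_i$ of $K_{X_i}^k(1)$ with
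\begin{equation}\label{eq:Xi}
\MA(\phi_i)=e^{-t_i\phi_i-(1-t_i)\psi_i\circ g_i}|\theta_i|^{2/k}.
\end{equation}
Both $\phi_i$ and $\psi_i\circ g_i$ are at most $\phi_{FS}+C$, so $\int_{X_i}e^{-\phi_{FS}}|\theta_i|^{2/k}\le C$. By the mean value inequality, a subsequence of $\theta_i$ converges locally uniformly to a holomorphic section $\theta$ on $W_{\rm reg}$. Since $\omega_i\ge C^{-1}\omega_{FS}$, equation (\ref{eq:Xi}) shows that $\theta\ne0$ on $W^\circ$. By Hurwitz's theorem $\theta$ vanishes nowhere on $W_{\rm reg}$. Thus $\mathcal O_W(1)\cong-kK_W$. Fatou's lemma gives $\int_We^{-\phi_{FS}}|\theta|^{2/k}<\infty$, so $W$ is klt. Kawamata-Viehweg vanishing gives $h^0(\mathcal O_W(1))=N+1$. Hence $(W,g)$ is a quasi-map.

On compact subsets of $W^\circ$, equation (\ref{eq:Xi}) and the lower bound for $\omega_i$ give an upper bound for $\omega_i$. The Evans-Krylov and Schauder estimates then give smooth convergence. Thus (\ref{eq:quasi}) holds on $W^\circ$, and neither side charges the complement.

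Let $d$ be the limit distance on $W$, and let $d^\circ$ be the length distance of $(W^\circ,dd^c\phi)$. Smooth convergence gives $d\le d^\circ$. For the converse, take a homogeneous polynomial $f\not\equiv0$ on $W$ which vanishes on $W\setminus W^\circ$, scaled so that $u=\log|f|^2_{FS}\le-1$. Since $dd^cu\ge-C\omega_i$ on $X_i$, integrating the Laplacian of $\log(-u)$ gives
\[
\int_{X_i}|\nabla\log(-u)|^2\,\omega_i^n\le C .
\]
Let $x,x'\in W\setminus\{f=0\}$, and take the balls of a small radius $\epsilon$ about the corresponding points of $X_i$. By the segment inequality \cite[Theorem 2.11]{CC}, some minimal geodesic joining the two balls has $\int|\nabla\log(-u)|\le C_\epsilon$, independently of $i$. These geodesics stay a definite distance away from $\{f=0\}$, in a region where the convergence is smooth. Hence $d^\circ(x,x')\le d(x,x')+4\epsilon$. By density $d=d^\circ$ on $W^\circ$, and $W^\circ$ is dense in $W$.
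\end{proof}

\begin{lemma}\label{lem:reductive}
Let $y=(W,g)$ be a quasi-map with stabilizer $H\subset G$.
\begin{enumerate}
\item Every holomorphic vector field $w$ on $W$ with $\iota_wdd^c(\psi\circ g)=0$ comes from the Lie algebra of $H$.
\item Any two solutions of (\ref{eq:quasi}) differ by an element of $H$ and a constant.
\item If $y$ is solvable, then $H$ is reductive.
\end{enumerate}
\end{lemma}

\begin{proof}
The embedding is given by a complete pluri-anticanonical system, so $w$ is induced by a traceless matrix, again written $w$. The assumption says that the distribution $w(\psi\circ g)$ is holomorphic over $W_{\rm reg}$. It is therefore a constant $c/k$. On $W^\circ$ we have $p^*\alpha(w,\bar w)=0$, and so $dp(w)=0$ because $\alpha$ is positive. This means that $gwz$ is a multiple of $gz$. By the homogeneity of $\psi$, the factor is $k\,w(\psi\circ g)=c$. As $\hat W$ spans $\C^{N+1}$, we get $gw=cg$. This proves (1).

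By Theorem \ref{thm:Bn}, $D$ is constant along the geodesic joining two solutions. So (2) follows from (1) and Theorem \ref{thm:Bn}(3).

For (3), let $\phi$ be a solution and let $K\subset H$ be the subgroup preserving $dd^c\phi$. It is closed and preserves the $L^2$ inner product defined by $\phi$, so it is compact. Apply Theorem \ref{thm:Bn}(3) and (1) to $\phi$ and its pull-back by an element of $H$. This gives $H=K\exp(\sqrt{-1}\operatorname{Lie}K)$. Hence $K$ is Zariski dense in $H$, and $H$ is reductive.
\end{proof}

Next we need some facts on test configurations. Let $Y$ be a $\Q$-Fano variety and $R(Y)=\bigoplus R_m$, where $R_m=H^0(Y,-mK_Y)$. A non-trivial special test configuration of $Y$ determines a valuation $v$, a positive multiple of $\ord_\Gamma$ for a prime divisor $\Gamma$ over $Y$. It has the following properties.
\begin{itemize}
\item[(T1)] The anticanonical ring of the central fibre is $\gr_vR(Y)$. With a fixed sign convention, the canonical lift of the $\C^*$-action has weight $a-mA_Y(v)$ on $\gr_v^aR_m$. The mean of $a/m$ over $\gr_vR_m$ tends to $S_Y(v)$. See \cite{BHJ1,Fujita}.
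\item[(T2)] Let $m$ be sufficiently divisible, and let $\sigma_j\in R_m$ induce a basis of $\gr_vR_m$. From every continuous psh metric $\phi^0$ there issues a geodesic ray $\phi^s$, $s\ge0$, with $|\phi^s-\phi^0|\le Cs$ and
\[
\Big|\phi^s-\frac1m\log\sum_je^{sv(\sigma_j)}|\sigma_j|^2\Big|\le C,\qquad E(\phi^s)=E(\phi^0)+sS_Y(v).
\]
See \cite[Section 2]{Berman} and \cite{BHJ2}.
\end{itemize}
When using (T2) we rescale so that $v=\ord_\Gamma$. On a resolution of $Y$ containing $\Gamma$, take a coordinate polydisc about a general point of $\Gamma=\{z_1=0\}$. Let $U_s$ be the part of it where $|z_1|^2\le e^{-s}$. In a local trivialization of the pull-back of $-K_Y$,
\begin{equation}\label{eq:tube}
\phi^s\le C\quad\text{on }U_s ,
\end{equation}
and the measure defined by a metric $\phi$ has density comparable to $e^{-\phi}|z_1|^{2A_Y(v)-2}$. Moreover, for $0\ne\sigma\in R_l$,
\begin{equation}\label{eq:recover}
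\log\sup_Y|\sigma|^2e^{-l\phi^s}=-sv(\sigma)+O(1).
\end{equation}
The lower bound follows from (\ref{eq:tube}). The upper bound holds because $\sigma^m$ is a linear combination of monomials in the $\sigma_j$ of value at least $mv(\sigma)$.

The next proposition adapts Berman's theorem \cite{Berman} to the twisted equation. We write $v(\chi)$ for the generic Lelong number of $\chi$ along $\Gamma$, scaled like $v$.

\begin{proposition}\label{prop:poly}
Suppose that (\ref{eq:twisted}) with $t=\delta$ has a solution on $Y$. Then for $v$ as above
\begin{equation}\label{eq:beta}
A_Y(v)-\delta S_Y(v)-(1-\delta)v(\chi)\ge0 .
\end{equation}
If equality holds, there is a holomorphic vector field $w$ with $\iota_wdd^c\chi=0$, and a lift of it acting diagonalizably on $R(Y)$ with real eigenvalues, such that $v(\sigma)$ is the least eigenvalue occurring in $\sigma$. In particular the eigenspace decomposition identifies $R(Y)$ with $\gr_vR(Y)$, and the test configuration is a product.
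\end{proposition}

\begin{proof}
A solution $\phi^0$ is continuous, because its Monge-Amp\`ere measure has an $L^q$ density with $q>1$ (see \cite{BBEGZ}). Let $\phi^s$ be the ray of (T2). On $U_s$ we have $\chi\le v(\chi)\log|z_1|^2+C$. Integrating over $U_s$ alone and using (\ref{eq:tube}), we get
\[
D(\phi^s)\le s\big(A_Y(v)-\delta S_Y(v)-(1-\delta)v(\chi)\big)+C .
\]
Since $\phi^0$ minimizes $D$, this proves (\ref{eq:beta}).

In the case of equality, $D(\phi^s)$ is convex, bounded above and minimal at $s=0$, so it is constant. Let $w$ be given by Theorem \ref{thm:Bn}(3). The flow of $\operatorname{Im}w$ preserves $\phi^0$, and hence the $L^2$ inner products on the $R_l$. So the flow of $\operatorname{Re}w$ acts on $R_l$ by $e^{s\Lambda/2}$ with $\Lambda$ Hermitian. This flow pulls $\phi^0$ back to $\phi^s$ up to a constant, which is linear in $s$ because $E$ is affine along both families. We absorb the constant by changing the lift. Then
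\[
\sup_Y|\sigma|^2e^{-l\phi^s}=\sup_Y|e^{-s\Lambda/2}\sigma|^2e^{-l\phi^0},
\]
and (\ref{eq:recover}) shows that $v(\sigma)$ is the least eigenvalue of $\Lambda$ occurring in $\sigma$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We shall show that two solvable quasi-maps in $\overline{Gx_0}$ which are close to each other lie in the same orbit. The first step is the slice argument of Donaldson \cite{Do}.

\begin{lemma}\label{lem:slice}
Let $y\in\overline{Gx_0}$ have reductive stabilizer $H$. For every $y'\in\overline{Gx_0}$ sufficiently close to $y$, there are $L\in G$ and a one-parameter subgroup $\lambda$ of $H$ such that $y=\lim_{\tau\to0}\lambda(\tau)Ly'$.
\end{lemma}

\begin{proof}
Embed $\mathcal P$ equivariantly in a projective space $\bP$. Since $H$ is reductive, $y$ is the origin of an affine chart on which $H$ acts linearly, and the tangent space of $Gy$ has an $H$-invariant complement $\mathcal N$ in this chart. The map $G\times_H\mathcal N\to\bP$ is \'etale on $G\times_H\mathcal N^\circ$ for an $H$-invariant Zariski open neighborhood $\mathcal N^\circ$ of $0$. Its fibres there are finite, so $\mathcal N^\circ\cap Gx_0$ is a finite union of orbits $Hz_j$.

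The map is also a local homeomorphism. So if $y'$ is close to $y$, some $z=Ly'$ lies in $\mathcal N$, is close to $0$, and belongs to one of the closures $\overline{Hz_j}$. If $z$ is close enough to $0$, this closure contains $0$. Then every $H$-invariant polynomial takes the same value at $z$ and at $0$, and the Hilbert-Mumford criterion provides $\lambda$.
\end{proof}

For a quasi-map $(Y,g')$ and a valuation $v$ on $Y$, let $v(g')$ be the least value of $v$ on the components of $g'$. Thus $v(\psi\circ g')=v(g')/k$, whatever $\psi$ is.

\begin{lemma}\label{lem:degeneration}
Let $y'=(Y,g')$ and $y=(W,g)$ be quasi-maps with $y=\lim_{\tau\to0}\lambda(\tau)y'$. Assume that $y$ is solvable and that $y\notin Gy'$. Then $\lambda$ defines a non-trivial special test configuration of $Y$ with central fibre $W$, and its valuation $v$ has the following properties.
\begin{enumerate}
\item The components of $g$ are the classes of the components of $g'$ in $\gr_v^{v(g')}R_k$.
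\item $A_Y(v)-\delta S_Y(v)-\frac{1-\delta}{k}v(g')=0$.
\end{enumerate}
Moreover $y'$ is not solvable.
\end{lemma}

\begin{proof}
The total space $\mathcal Y$ of the degeneration has normal fibres, so it is normal. The classes $\mathcal O(1)$ and $-kK_{\mathcal Y}$ agree off the central fibre, which is irreducible and principal, so they agree everywhere. Since $W$ is klt, $\mathcal Y$ is special. It is non-trivial because $\lambda$ is non-trivial and $W$ lies in no hyperplane.

Choose coordinates in which $\lambda(\tau)z=(\tau^{-m_j}z_j)_j$. The $z_j$ are linearly independent on $W$. Hence, up to a common additive constant, $v(\sum c_jz_j)$ is the least $m_j$ with $c_j\ne0$. The projective limit of $g'\lambda(\tau)^{-1}$ retains those non-zero columns of $g'$ for which $m_j$ is least. This proves (1).

For a one-parameter subgroup $\lambda'$ fixing $y$, let $e_0$ be the limit of $1/m$ times the mean weight of its canonical action on $H^0(W,-mK_W)$. Let $ke_1$ be the common weight of the non-zero components of $g$. Put
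\[
\Fut_y(\lambda')=-\delta e_0-(1-\delta)e_1 .
\]
For $\lambda'=\lambda$, (T1) and (1) give $e_0=S_Y(v)-A_Y(v)$ and $e_1=v(g')/k-A_Y(v)$. So the left side of (2) equals $\Fut_y(\lambda)$. The same computation applies to the product test configurations of $W$ defined by $\lambda$ and $\lambda^{-1}$. Since $y$ is solvable, Proposition \ref{prop:poly} gives $\Fut_y(\lambda^{\pm1})\ge0$. But $\Fut_y(\lambda^{-1})=-\Fut_y(\lambda)$, and (2) follows.

Suppose that $y'$ were solvable. By (2) we would be in the equality case of Proposition \ref{prop:poly}. By Lemma \ref{lem:reductive}(1), the components of $g'$ would lie in a single eigenspace of $w$. By (1), the isomorphism $R(Y)\cong\gr_vR(Y)=R(W)$ would then carry $g'$ to $g$. Both varieties are embedded by complete linear systems, so this would give $y\in Gy'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\alpha_0,\alpha_1\in c_1(X)$ be K\"ahler forms and put $\alpha_\kappa=(1-\kappa)\alpha_0+\kappa\alpha_1$. By uniqueness and the implicit function theorem, the solution of (\ref{eq:CM}) for $\alpha_\kappa$ depends continuously on $(\kappa,t)$. So we have a continuous map
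\[
x:[0,1]\times[\delta/2,\delta)\longrightarrow\mathcal P/SU(N+1).
\]
Its limit set
\[
\mathcal C=\bigcap_{t<\delta}\overline{x([0,1]\times[t,\delta))}
\]
is a decreasing intersection of compact connected sets. Hence it is non-empty and connected.

By Proposition \ref{prop:limit}, every point of $\mathcal P$ over $\mathcal C$ is a solvable quasi-map in $\overline{Gx_0}$. Let $y$ be such a point. Its stabilizer is reductive by Lemma \ref{lem:reductive}. If $y'$ is another such point close to $y$, then Lemma \ref{lem:slice} degenerates a translate of $y'$ to $y$, and Lemma \ref{lem:degeneration} forces $y\in Gy'$. Thus the $G$-orbit is locally constant on $\mathcal C$, and $\mathcal C$ lies in a single orbit. As $\alpha_1$ was arbitrary, this orbit contains the limit points for every initial metric.

Let $y_\infty=(X_\infty,g_\infty)$ be a point of this orbit, with associated $p$ and $B$. Statement (1) follows from Proposition \ref{prop:limit} and Lemma \ref{lem:reductive}(2). These also show that every sequence $t_i\to\delta$ has a subsequence which converges, in the manner stated in (2), to one and the same limit. This proves (2).

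We have $y_\infty\notin Gx_0$, since otherwise Proposition \ref{prop:limit} would solve (\ref{eq:CM}) at $t=\delta$. Apply Lemmas \ref{lem:slice} and \ref{lem:degeneration} to a point of $Gx_0$ close to $y_\infty$. We obtain a non-trivial special test configuration of $X$ with central fibre $X_\infty$. Let $v_\infty$ be its valuation. The components of ${\rm id}$ have no common zero, so $v_\infty({\rm id})=0$. Lemma \ref{lem:degeneration}(2) now says that $v_\infty$ is optimal.

By \cite[Theorem 1.1]{BLZ}, $\delta(X_\infty)=\delta$, and every optimal valuation $v$ of $X_\infty$ comes from a special test configuration. For such $v$ the left side of (\ref{eq:beta}), with $\chi=\psi\circ g_\infty$, is $-(1-\delta)v(\chi)\le0$. So equality holds in Proposition \ref{prop:poly}, and the test configuration is a product. Thus $X_\infty$ is twisted K-polystable, and (3) is proved.
\end{proof}

\section{Proof of Theorem \ref{thm:volume} and Corollary \ref{cor:futaki}}

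Nadel's argument differentiates the equation along a holomorphic vector field. An optimal valuation need not come from a vector field, so we differentiate along its geodesic ray instead. We move the twisting metric at the same time, in a way that does not affect the slope at infinity.

\begin{proposition}\label{prop:concentration}
Let $v$ be an optimal valuation with center $Z_v$. Let $\tau_1,\dots,\tau_r$ be sections of $-lK_X$ which generate $\mathcal I_{Z_v}(-lK_X)$, and put $q=\sum|\tau_j|^2e^{-l\psi}$. Then
\[
\int_Xq\,d\mu_t\le C(\delta-t)\qquad\text{for }0<t<\delta .
\]
\end{proposition}

\begin{proof}
We may assume that $v=\ord_\Gamma$. Multiply the $\tau_j$ by a small constant, so that $\psi'=\psi+\frac1l\log(1-q)$ is smooth with positive curvature. Then
\[
\psi^s=\frac1l\log\Big(e^{l\psi'}+e^s\sum_j|\tau_j|^2\Big)=\psi+\frac1l\log\big(1+(e^s-1)q\big)
\]
is a subgeodesic with $\psi^0=\psi$. Since $v(\tau_j)\ge1$, we have $\psi^s\le C$ on $U_s$.

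Fix $t$, and let $\phi^s$ be the ray of (T2) issuing from $\phi_t$. By Theorem \ref{thm:Bn}(1) the function
\[
f(s)=-tE(\phi^s,\phi_t)-\log\int_Xe^{-t\phi^s-(1-t)\psi^s}
\]
is convex, and $f(0)=0$. Integrating over $U_s$ and using (\ref{eq:tube}), we find
\[
f(s)\le s\big(A_X(v)-tS_X(v)\big)+C_t=s(\delta-t)S_X(v)+C_t .
\]
By convexity it follows that $f(s)\le s(\delta-t)S_X(v)$ for all $s\ge0$.

On the other hand, $\phi^s-\phi_t$ and $\psi^s-\psi$ are uniformly $O(s)$ as $s\to0$. Also $E(\phi^s,\phi_t)\le\int(\phi^s-\phi_t)\,d\mu_t$ by the concavity of $E$. Therefore
\begin{align*}
f(s)&=-tE(\phi^s,\phi_t)+\int_X\big(t(\phi^s-\phi_t)+(1-t)(\psi^s-\psi)\big)\,d\mu_t+O(s^2)\\
&\ge s\,\frac{1-t}{l}\int_Xq\,d\mu_t+O(s^2).
\end{align*}
Letting $s\to0$ gives $\int q\,d\mu_t\le lS_X(v)(\delta-t)/(1-\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Let $Z'$ be the closure of the image of $p$. Take a sequence as in Proposition \ref{prop:limit}, with $\psi_i=\psi$. We have $\mu_{t_i}=(g_i)_*\MA(\phi_i)$. The maps $g_i$ converge to $p$ locally uniformly on $W^\circ$, and $W^\circ$ carries all of the limit mass. Hence $\mu_{t_i}\to p_*\MA(\phi)$. By Theorem \ref{thm:main}(1) this limit is $\mu_\infty$, independently of the sequence. So $\mu_t\to\mu_\infty$. The form $\omega_\infty^n$ is positive on $X_\infty^\circ$, so the support of $\mu_\infty$ is $Z'$.

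For every optimal valuation $v$, Proposition \ref{prop:concentration} gives $\int q\,d\mu_\infty=0$, that is, $Z'\subset Z_v$. Now consider the optimal valuation $v_\infty$ of the previous section. By Lemma \ref{lem:degeneration}(1), pull-back by $g_\infty$ sends a homogeneous polynomial on $X$ to its class in $\gr^0_{v_\infty}R(X)$. So the polynomial vanishes on $Z'$ exactly when $v_\infty$ is positive on it. Thus $Z'$ is the center of $v_\infty$, and $Z'=Z$.

Finally, $e^{-t\varphi_t}\alpha^n$ is uniformly comparable to $\mu_t$. Hence (1) implies (2) by Proposition \ref{prop:concentration} for $v_\infty$. Clearly (2) implies (3). If (3) holds, then $\int_U|f|^2d\mu_\infty=0$ by weak convergence, and this gives (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:futaki}]
Along the sequence defining a multiplier ideal subvariety, the volume of any compact set disjoint from the subvariety tends to zero \cite[Proposition 4.1]{N2}. So the subvariety contains the support $Z$ of $\mu_\infty$.

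The Ricci potential of $\omega_t$ is $(t-1)\varphi_t$ up to a constant. Hence $F(\xi)=(t-1)\int\xi(\varphi_t)\,\omega_t^n$. The Lie derivative of $e^{h-t\varphi_t}\alpha^n$ along $\xi$ has integral zero, which gives the identity used in \cite{N2,FS},
\[
\int_X\dv(\xi)\,\omega_t^n=\frac t{t-1}F(\xi).
\]
Now let $t\to\delta$.
\end{proof}

\section{Proof of Theorem \ref{thm:rate}}

In this section $t\ge\delta/2$. For a bounded psh metric $\phi$ on $-K_X$ put
\[
D_t(\phi)=-tE(\phi,\psi)-\log\int_Xe^{-t(\phi-\psi)}e^{-\psi}.
\]
H\"older's inequality and differentiation in $t$ give
\begin{equation}\label{eq:Dt}
D_\delta(\phi)\le\frac\delta tD_t(\phi),\qquad|D_t(\phi)-D_\delta(\phi)|\le(\delta-t)\osc(\phi-\psi).
\end{equation}
Put
\[
M(t)=D_t(\phi_t)=\min D_t,\qquad r(t)=E(\phi_t,\psi)-\int_X\varphi_t\,d\mu_t .
\]
Then $M\le D_t(\psi)=0$ and $M'=-r$. The function $r$ is Aubin's functional $(I-J)(\varphi_t)$. The estimate of Bando and Mabuchi \cite{BM} and the standard second order estimate give
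\begin{equation}\label{eq:classical}
r\le\osc\varphi_t\le(n+1)r+C,\qquad e^{-C(r+1)}\alpha\le\omega_t\le e^{C(r+1)}\alpha .
\end{equation}
So it suffices to estimate $r$. Note that $r(t)\to\infty$, since (\ref{eq:CM}) has no solution at $t=\delta$.

\begin{proof}[Proof of the lower bound]
Let $\Delta_t={\rm tr}_{\omega_t}dd^c$, and let $\xi$ be the $(1,0)$-gradient of $\dot\varphi_t$ with respect to $\omega_t$. We have $\Delta_t\dot\varphi_t+t\dot\varphi_t=-\varphi_t$. The Bochner formula gives, as in \cite{BM},
\begin{equation}\label{eq:bochner}
r'=-\int_X\varphi_t\Delta_t\dot\varphi_t\,d\mu_t=\int_X\xi(\varphi_t)\,d\mu_t=\int_X\big(|\bar\partial\xi|^2_{\omega_t}+(1-t)|\xi|^2_\alpha\big)\,d\mu_t .
\end{equation}
Since $\Delta_t\varphi_t\le n$, we have $\int|\partial\varphi_t|^2_{\omega_t}d\mu_t\le n\osc\varphi_t$. By the Cauchy-Schwarz inequality, (\ref{eq:classical}) and (\ref{eq:bochner}),
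\[
(r')^2\le n\osc\varphi_t\int_X|\xi|^2_{\omega_t}d\mu_t\le Ce^{Cr}r' .
\]
Thus the derivative of $e^{-Cr}$ is bounded. As $e^{-Cr}$ tends to $0$ at $\delta$, we get $e^{-Cr(t)}\le C'(\delta-t)$.
\end{proof}

The upper bound follows from the next statement. Let $M_*=\lim_{t\to\delta}M(t)$.

\begin{proposition}\label{prop:test}
$M_*$ is finite. For every small $\tau>0$ there is a bounded psh metric $\tilde\phi_\tau$ on $-K_X$ with
\[
D_\delta(\tilde\phi_\tau)\le M_*+\tau,\qquad\osc(\tilde\phi_\tau-\psi)\le C\log(1/\tau).
\]
\end{proposition}

Indeed, $r$ is increasing by (\ref{eq:bochner}). Taking $\tau=\delta-t$ and using (\ref{eq:Dt}), we obtain
\[
(\delta-t)\,r(t)\le M(t)-M_*\le D_t(\tilde\phi_\tau)-M_*\le(\delta-t)\Big(1+C\log\frac1{\delta-t}\Big).
\]

\begin{proof}[Proof of Proposition \ref{prop:test}]
Take a sequence as in the proof of Proposition \ref{prop:limit}, with $\psi_i=\psi$. Thus $X_i=L_iX\to W$, $g_i\to g$, $\theta_i\to\theta$ and $\phi_i\to\phi_\infty$. We shall replace this sequence by a semialgebraic curve. For this we first express $D_\delta$ through finitely many algebraic parameters.

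Choose a linear map $\pi:\C^{N+1}\to\C^{n+1}$ whose kernel meets $\hat W$ only at $0$. On every $Y$ near $W$ it defines a finite map to $\bP^n$ of degree $d=k^nV$, and $\rho=\frac1k\log|\pi z|^2$ is a bounded psh metric. Let $\Omega$ be a nowhere vanishing section of $K_{\bP^n}(n+1)$. Then $(\pi^*\Omega)^k/\theta_i$ and $(\pi^*\Omega)^k/\theta$ are sections of $\mathcal O(k(n+1)-1)$ on $X_i$ and on $W$.

For a fixed large $l$, their $l$-th powers are restrictions of homogeneous polynomials $Q_i$ and $Q$, which we take orthogonal to the ideals of $X_i$ and $W$. In this degree the ideals of the $X_i$ converge to that of $W$. The $Q_i$ are bounded, since otherwise a limit of $Q_i/\|Q_i\|$ would both vanish on $W$ and be orthogonal to its ideal. Hence $Q_i\to Q$.

For a triple $T=(Y,g',Q')$ and a metric $\phi$ on $Y$ put
\begin{equation}\label{eq:DT}
D_T(\phi)=-\delta E(\phi,\rho)-\log\int_Ye^{-\delta\phi-(1-\delta)\psi\circ g'}|Q'|^{-2/(kl)}|\pi^*\Omega|^2 .
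\end{equation}
Let $T_i=(X_i,g_i,Q_i)$ and $T_\infty=(W,g,Q)$. The integrand in $D_{T_\infty}(\phi_\infty)$ is $\MA(\phi_\infty)$. The integrand in $D_{T_i}(\phi_i)$ is $e^{(\delta-t_i)(\psi\circ g_i-\phi_i)}\MA(\phi_i)$, where the exponential factor is bounded and tends to $1$ on $W^\circ$. The functions $\phi_i-\rho$ are uniformly bounded and converge smoothly on $W^\circ$, and none of the mixed Monge-Amp\`ere measures loses mass. Hence
\begin{equation}\label{eq:DTlimit}
D_{T_i}(\phi_i)\to D_{T_\infty}(\phi_\infty).
\end{equation}

Let $\theta_X$ be the section identifying $\mathcal O_X(1)$ with $-kK_X$. Call $T=(Y,g',Q')$ \emph{admissible} if $\ker\pi\cap\hat Y=0$ and there are $L\in GL_{N+1}(\C)$ and $b,b'\in\C^*$ with
\[
Y=LX,\qquad g'=bL^{-1},\qquad Q'|_Y=b'\big((\pi^*\Omega)^k/L_*\theta_X\big)^l .
\]
The $T_i$ are admissible. For admissible $T$, a change of variables gives
\[
D_\delta(\phi\circ L)=D_T(\phi)+\log c,\qquad c=e^{-\delta E(\rho\circ L,\psi)}|b|^{-2(1-\delta)/k}|b'|^{-2/(kl)} .
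\]
If ${\rm Ch}_X$ denotes the Chow form of $X$, then
\[
E(\rho\circ L,\psi)=\frac{1}{k(n+1)d}\log|{\rm Ch}_X(\pi L)|^2+{\rm const}.
\]
To see this classical formula, regard the left side as a function of the matrix $\pi L$. Off the irreducible hypersurface $\{{\rm Ch}_X=0\}$ it is pluriharmonic, because the curvature of the family of metrics is pulled back from $\bP^n$. It is also locally bounded above, and homogeneity then determines it. Since $\delta$ is rational, we conclude that $c$ is a semialgebraic function on the semialgebraic set of pairs $(L,T)$.

Let $c_i=c(L_i,T_i)$. By (\ref{eq:Dt}) we have $\log c_i+D_{T_i}(\phi_i)\le\frac\delta{t_i}M(t_i)$. By (\ref{eq:DTlimit}) we may therefore assume that $c_i\to c_\infty\in[0,\infty)$, with
\begin{equation}\label{eq:cinfty}
\log c_\infty+D_{T_\infty}(\phi_\infty)\le M_* .
\end{equation}
The curve selection lemma and semialgebraic choice \cite{BCR} give a semialgebraic family $(L_\tau,T_\tau)$, $0<\tau\ll1$, with $(T_\tau,c_\tau)\to(T_\infty,c_\infty)$. Semialgebraic functions of one variable have Puiseux expansions. So after replacing $\tau$ by a power,
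\[
{\rm dist}(T_\tau,T_\infty)+|c_\tau-c_\infty|\le\tau,\qquad\|L_\tau^{\pm1}\|\le\tau^{-C}.
\]
Here distances in ${\rm Hilb}$ are measured in a projective embedding.

Let $\phi'_\tau$ be the metric which Lemma \ref{lem:transplant} in the Appendix provides for $T_\tau$, and put $\tilde\phi_\tau=\phi'_\tau\circ L_\tau$. Then $\osc(\tilde\phi_\tau-\psi)\le C\log(1/\tau)$ and
\[
D_\delta(\tilde\phi_\tau)\le D_{T_\infty}(\phi_\infty)+\log(c_\infty+\tau)+C\tau^a .
\]
If $c_\infty=0$, then (\ref{eq:Dt}) would give $D_t(\tilde\phi_\tau)\to-\infty$ as $\tau\to0$, for a fixed $t$ close to $\delta$. This is impossible because $D_t$ has a minimum. Thus $c_\infty>0$. By (\ref{eq:cinfty}), $M_*$ is finite and $D_\delta(\tilde\phi_\tau)\le M_*+C\tau+C\tau^a$. Replacing $\tau$ by a power once more proves the proposition, and with it Theorem \ref{thm:rate}.
\end{proof}

\section{Applications of Theorems \ref{thm:main} and \ref{thm:volume}}

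The number $\delta$ is the greatest lower bound on the Ricci curvature of K\"ahler metrics in $c_1(X)$ \cite{Sz1}. We can now decide when a singular metric attains it.

\begin{corollary}
A K-unstable Fano manifold $X$ is twisted K-polystable if and only if there is a positive current $\omega\in c_1(X)$ with bounded potentials and $\Ric(\omega)\ge\delta\omega$, in the sense that (\ref{eq:twisted}) holds with $t=\delta$ for some psh metric $\chi$.
\end{corollary}

\begin{proof}
If $X$ is twisted K-polystable, then $X_\infty\cong X$ by Theorem \ref{thm:main}(3), and we take $\omega=\omega_\infty$. Conversely, given $\omega$, every optimal valuation gives equality in (\ref{eq:beta}), and so it induces a product.
\end{proof}

Next let $X$ be toric, with reflexive polytope $\Pi$ and barycenter $b_\Pi\ne0$. The variety $Z$ is irreducible and invariant under all automorphisms, so it is the orbit closure attached to a face of $\Pi$. To find the face, take $\alpha$ invariant under the compact torus, with moment map $\mathbf m$. For the vector field $\xi$ generated by a real vector $\eta$ one has $\dv(\xi)=-\langle\mathbf m,\eta\rangle$ (see \cite[Section 2]{FS}), and hence $F(\xi)=-V\langle b_\Pi,\eta\rangle$. So (\ref{eq:localization}) becomes
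\[
\int_Z\mathbf m\,d\mu_\infty=-\frac{\delta}{1-\delta}\,b_\Pi .
\]
Since $\mu_\infty$ has full support in $Z$, the face is the one containing this point in its relative interior. This is the face which appears in Li's work \cite{Li1,Li2}. By Theorem \ref{thm:volume}, its orbit closure is the exact locus of concentration for every initial metric, invariant or not.

For the blow-up of $\C\bP^2$ at one point, $\delta=6/7$ and $Z$ is the exceptional curve. For the blow-up at two points, $\Pi$ has vertices $(1,0)$, $(1,-1)$, $(-1,-1)$, $(-1,1)$, $(0,1)$. Here $b_\Pi=-\frac2{21}(1,1)$ and $\delta=21/25$, so the point above is $(\frac12,\frac12)$. Thus $Z$ is the middle one of the three $(-1)$-curves.

\section{Appendix}

We keep the notation of the proof of Proposition \ref{prop:test}. By Theorem \ref{thm:compact}, $\phi_\infty-\rho$ is H\"older continuous of exponent $\gamma$ on $W$, and $dd^c\rho\le C\,dd^c\phi_\infty$.

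\begin{lemma}\label{lem:transplant}
There are $a,C>0$ with the following property. If $\tau$ is small and $T=(Y,g',Q')$ is admissible with ${\rm dist}(T,T_\infty)\le\tau$, then $Y$ carries a psh metric $\phi'$ with $|\phi'-\rho|\le C$ and
\[
D_T(\phi')\le D_{T_\infty}(\phi_\infty)+C\tau^a .
\]
\end{lemma}

\begin{proof}
For $\zeta\in\C^{n+1}\setminus0$ let $w_1(\zeta),\dots,w_d(\zeta)$ be the points of $\hat W$ over $\zeta$, counted with multiplicity. All estimates below are stated for $|\zeta|=1$ and extend by homogeneity. The fibre of $\hat Y$ over $\zeta$, as an unordered $d$-tuple, depends continuously and semialgebraically on $(Y,\zeta)$. By the \L ojasiewicz inequality there is $a_0\in(0,\frac12]$ such that, with $\eta=\tau^{a_0}$, the fibres of $\hat Y$ and $\hat W$ can be matched within distance $\eta^2$. Put $\epsilon=\eta^\gamma$. Choose a non-zero homogeneous polynomial $\Theta(\zeta)$ such that, where $\Theta\ne0$, the $w_j$ are distinct, $gw_j\ne0$ and $Q(w_j)\ne0$.

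We first construct $\phi'$. For $z\in\hat Y$ with $\zeta=\pi z$ and $\Theta(\zeta)\ne0$, put
\[
\Phi_j(z)=\phi_\infty(w_j)+\frac\epsilon k\sum_{i\ne j}\log|z-w_i|^2,\qquad
\Phi(z)=\max\{\Phi_j(z):|z-w_j|<\eta|\zeta|\}.
\]
The $w_j$ are locally holomorphic in $z$, so each $\Phi_j$ is locally psh or identically $-\infty$. Let $w_{j_0}$ be the point nearest to $z$, so that $|z-w_{j_0}|\le\eta^2$. If $\eta/2\le|z-w_j|\le2\eta$, then for small $\tau$
\[
\Phi_j-\Phi_{j_0}=\phi_\infty(w_j)-\phi_\infty(w_{j_0})+\frac\epsilon k\log\frac{|z-w_{j_0}|^2}{|z-w_j|^2}\le C\eta^\gamma+\frac{2\epsilon}k\log(2\eta)<0 .
\]
Hence the indices near the cut-off never attain the maximum. So $\Phi$ is locally the maximum of a fixed set of the $\Phi_j$, and it is psh. It is bounded above on $\{|\zeta|=1\}$, so it extends as a psh function across $\{\Theta=0\}$. Its degree of homogeneity is $1+(d-1)\epsilon$ times that of a metric. We define
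\[
\phi'=\max\Big\{\frac{\Phi}{1+(d-1)\epsilon},\ \rho-C_0\Big\},\qquad C_0=1+\sup_W|\phi_\infty-\rho| .
\]
This is a psh metric with $|\phi'-\rho|\le C$.

Next we compare $Y$ and $W$ away from $\{\Theta=0\}$. By the \L ojasiewicz inequality again, there is $a_1>0$ such that over $\{|\Theta|>\eta^{a_1}\}$ the numbers $|w_i-w_j|$ for $i\neq j$, $|gw_j|$ and $|Q(w_j)|$ are all at least $3\eta$. Let $Y^*$ and $W^*$ be the parts of $Y$ and $W$ over this region. On $Y^*$ only the nearest point $w=w_{j_0}$ enters the definition of $\Phi$. The map $w:Y^*\to W^*$ is biholomorphic and commutes with $\pi$. On $Y^*$ we have
\begin{equation}\label{eq:compare}
\phi'=\phi_\infty\circ w+O(\epsilon|\log\eta|),\qquad dd^c\phi'\ge(1-C\epsilon)\,w^*dd^c\phi_\infty .
\end{equation}
Since $|g'z-gw|+|Q'(z)-Q(w)|\le C\eta^2$, we also have
\begin{equation}\label{eq:compare2}
\psi(g'z)=\psi(gw)+O(\eta),\qquad|Q'(z)|=(1+O(\eta))\,|Q(w)| .
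\end{equation}

On a log resolution, the density of $\MA(\phi_\infty)$ is locally comparable to an integrable product of powers of the moduli of the coordinates. So a small negative power of $|\Theta|$ is integrable against it, and $\MA(\phi_\infty)(W\setminus W^*)\le C\tau^a$ for some $a>0$. From now on $a$ may decrease from line to line. By (\ref{eq:compare}) and (\ref{eq:compare2}), the integral in $D_T(\phi')$ is at least $1-C\tau^a$, even when restricted to $Y^*$. The integral in $D_{T_\infty}(\phi_\infty)$ equals $1$.

It remains to compare the energies. Consider the probability measures
\[
\nu_j=V^{-1}(dd^c\phi_\infty)^j\wedge(dd^c\rho)^{n-j}\ \text{ on }W,\qquad
\nu_j'=V^{-1}(dd^c\phi')^j\wedge(dd^c\rho)^{n-j}\ \text{ on }Y .
\]
Since $\nu_j\le C\MA(\phi_\infty)$, we have $\nu_j(W^*)\ge1-C\tau^a$. By (\ref{eq:compare}) and $\rho\circ w=\rho$, we have $\nu_j'\ge(1-C\epsilon)w^*\nu_j$ on $Y^*$. As $\nu_j'$ has mass one, it differs from $w^*(\nu_j|_{W^*})$ by at most $C\tau^a$ in total variation. Together with (\ref{eq:compare}) and the bound on $\phi'-\rho$, this gives $|E(\phi',\rho)-E(\phi_\infty,\rho)|\le C\tau^a$. The lemma now follows from (\ref{eq:DT}).
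\end{proof}

\end{document}
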